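\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Pb}{\mathbb P}
\newcommand{\Cb}{\mathbb C}
\newcommand{\Db}{\mathbb D}
\newcommand{\eb}{\mathbf e}
\newcommand{\ddc}{{dd^c}}
\newcommand{\supp}{{\rm supp}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\Crit}{{\rm Crit}}

\title{Abundance of strange attractors and of empty Fatou sets for endomorphisms of $\mathbb P^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $k\geq2$ and $d\geq2.$ We show that the holomorphic endomorphisms of degree $d$ of $\Pb^k$ whose Fatou set is empty form a set of positive Lebesgue measure. The maps we obtain have a topologically mixing attractor, different from $\Pb^k,$ which is Zariski dense and is the support of a hyperbolic measure. This gives counterparts in several complex variables of theorems of Rees and of Benedicks and Carleson.
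\end{abstract}

\section{Introduction}

Let $\mathcal H_d(\Pb^k)$ be the space of holomorphic endomorphisms of $\Pb^k$ of algebraic degree $d\geq2,$ and let $f$ be one of them. If $U$ is a non-empty open set with $f(U)\Subset U,$ then $A=\cap_{n\geq0}f^n(U)$ is an \textit{attracting set}, with \textit{basin} $\cup_{n\geq0}f^{-n}(U).$ It is an \textit{attractor} if it contains a dense orbit. The \textit{Fatou set} of $f$ is the largest open set on which the iterates form a normal family, and its complement is the \textit{Julia set}.

Attracting sets carry invariant currents and measures, which have been studied by Dinh \cite{Di}, Daurat \cite{Da} and Taflin \cite{T1,T2}. Much less is known about attractors, because a trapping region survives a perturbation while a dense orbit may not. Attractors other than cycles and $\Pb^k$ were constructed in \cite{FW,JW,FS,Ro,T3}. As far as we know, all existing examples rely on an algebraic structure, such as an invariant subvariety or an invariant pencil, and are confined to a subset of $\mathcal H_d(\Pb^k)$ of measure zero. This leaves open whether such attractors can be seen for a map chosen at random.

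The situation is similar for the Fatou set. For $k=1,$ Rees \cite{Re} proved that it is empty for a set of maps of positive measure, see also \cite{As,AGMV}. For $k\geq2,$ the examples we are aware of come from algebraic constructions, such as Latt\`es maps, symmetric products and postcritically finite maps (see \cite{SZ} for the last class). Our main result answers both questions, in all dimensions and degrees.

\begin{theorem}\label{th main}
Let $k\geq2$ and $d\geq2.$ There is a subset of $\mathcal H_d(\Pb^k)$ of positive Lebesgue measure whose elements $f$ have the following properties.
\begin{enumerate}
\item The Fatou set of $f$ is empty.
\item The map $f$ has an attractor $A\neq\Pb^k,$ on which it is topologically mixing. The set $A$ is Zariski dense and its basin is dense in $\Pb^k.$
\item The set $A$ is the support of a mixing invariant measure of entropy $\log d,$ with one Lyapunov exponent at least $(\log d)/2$ and $k-1$ negative ones.
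\end{enumerate}
\end{theorem}

In particular, $A$ contains a dense orbit along which the derivative grows exponentially, so it is a \textit{strange attractor} in the sense of \cite{MV}.

The attractors belong to the class of attracting sets considered in \cite{T1}. Write the points of $\Pb^k$ as $[X:Y]$ with $X\in\Cb^2$ and $Y\in\Cb^{k-1},$ and set
$$L=\{Y=0\},\quad \pi[X:Y]=[X:0],\quad U_\varrho=\{|Y|<\varrho|X|\},\quad U=U_1.$$
Let $\omega$ be the Fubini-Study form and $T=\lim d^{-n}(f^n)^*\omega$ the Green current of $f,$ see \cite{DS}. Suppose that $f(U)\Subset U$ and that $\|\wedge^2Df\|<1$ on $\overline U.$ By \cite{Di} and \cite{T1}, the currents $d^{-n}(f^n)_*[L]$ converge to a current $\tau$ supported in $A=\cap f^n(U),$ and the \textit{equilibrium measure} $\nu=\tau\wedge T$ is invariant and mixing, with the entropy and the exponents stated in (3). The problem is therefore to show that $\nu$ fills $A.$ This fails, for instance, as soon as $U$ contains an attracting cycle.

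In Section \ref{sec lattes} we define a family $(g_\lambda)$ of rational maps of degree $d$ of $L,$ with homogeneous lifts $G_\lambda,$ such that $g_0$ is a Latt\`es map. If $H$ is a homogeneous polynomial self-map of $\Cb^{k+1}$ of degree $d,$ let $f_{\lambda,H}$ be the map induced by $(G_\lambda(X),0)+H(X,Y).$ When $\lambda$ and $H$ are small, it satisfies the two conditions above.

\begin{theorem}\label{th local}
Let $\varepsilon>0.$ For every small enough $r>0$ there is $b>0$ with the following property. If $\|H\|\leq b,$ then for all $\lambda$ in the disc $\Db(0,r),$ outside a set of area at most $\varepsilon r^2,$ such that $f_{\lambda,H}$ is an endomorphism of $\Pb^k,$ the Julia set of $f_{\lambda,H}$ contains $U$ and $\supp(\nu)=A.$
\end{theorem}

The proof follows the strategy invented by Benedicks and Carleson \cite{BC} for real H\'enon maps and developed in \cite{MV,Vi,WY}. From these works we take the dynamically defined critical points, the bound periods, the essential returns and the counting of critical points. Takahasi \cite{Tk} gave a definition of critical points in terms of derivatives only, and ours is of this kind. Our area estimate is in the spirit of Tsujii's argument for interval maps \cite{Ts}. We do not use any result from these papers.

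Holomorphy shortens the argument in two ways. Cauchy's estimates show that near a critical orbit a long iterate factors, up to a negligible error, through a function of one variable. Koebe's theorem then replaces the distortion estimates. In Section \ref{sec julia}, we rule out all Fatou components in $U,$ including wandering ones, by a three circles argument. We then obtain $\supp(\nu)=A$ from Dinh's structural discs and Harnack's inequality, in the manner of \cite{T1}.

\section{Perturbations of a Latt\`es map}\label{sec lattes}

Identify $L$ with the quotient of the torus $\Cb/(\mathbb Z+i\sqrt d\,\mathbb Z)$ by $\xi\mapsto-\xi.$ Multiplication by $i\sqrt d$ induces a rational map $g$ of degree $d,$ whose equilibrium measure has full support. Let $P$ be the image of the four $2$-torsion points and $\Crit$ the critical set of $g.$ The critical points are simple, and $g^{-1}(P)$ is the disjoint union of $P$ and $\Crit.$

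Let $G=(G^1,G^2)$ be a lift of $g.$ Since $G^1$ and $G^2$ are coprime, each binary form of degree $2d$ equals $G^1\widetilde G^2-G^2\widetilde G^1$ for some pair $\widetilde G$ of degree $d.$ We take a form which vanishes exactly on $P$ and set $G_\lambda=G+\lambda\widetilde G.$ Thus $g_\lambda=g$ on $P,$ and $\partial_\lambda g_\lambda|_{\lambda=0}$ does not vanish outside $P.$

Near each point of $P$ we have a coordinate $u,$ the square of a translation coordinate of the torus, in which $g$ is $u\mapsto-d\cdot u.$ Fix a small $\varrho_0$ and let $V$ be the union of the four discs $\{|u|<\varrho_0\}.$ The flat metric has density $1/(2|u|^{1/2})$ there. In this formula we replace $|u|$ by $\vartheta(|u|),$ where $\vartheta$ is smooth, positive, constant near $0,$ equal to the identity beyond $\varrho_0/2,$ and $\vartheta(\varrho)/\varrho$ is non-increasing. This gives a smooth metric on $L,$ which is at most the flat one and equal to it outside $V.$ Discs $\Db(z,s)\subset L$ and norms of derivatives refer to this metric.

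\begin{lemma}\label{le branch}
For $s_0>0$ small enough, each $z\in L\setminus\Crit$ has an integer $p=p(z)\geq1$ such that the branch $\chi_0$ of $g^{-p}$ sending $g^p(z)$ to $z$ is defined on $\Db(g^p(z),3s_0),$ with
$$|(g^j\circ\chi_0)'|\leq e^{-(p-j)/4}\quad\text{for }0\leq j\leq p.$$
The function $p$ equals $1$ on $V$ and is bounded outside any neighborhood of $\Crit.$
\end{lemma}
\begin{proof}
Near $\overline V$ we have $|g'|=d\,(\vartheta(|u|)/\vartheta(d|u|))^{1/2}\geq\sqrt d,$ which settles the case $z\in V.$ Otherwise, let $p\geq1$ be the first time with $g^p(z)\notin V.$ It is bounded in terms of $\dist(g(z),P).$ Comparison with the flat metric gives $|(g^{p-j})'(g^j(z))|\geq d^{(p-j)/2}.$ The branches $g^j\circ\chi_0$ are univalent on a disc of fixed radius disjoint from $P,$ and they omit $P.$ Since $\sqrt d>e^{1/4},$ Koebe's theorem gives the result.
\end{proof}

\begin{lemma}\label{le start}
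For $r$ small there is an integer $n_r$ with $d^{n_r}\asymp1/r$ and the following property. If $v(\lambda)$ is the image of a critical point of $g_\lambda,$ followed holomorphically, then for $|\lambda|\leq3r$ and $j\leq n_r$ the point $g_\lambda^j(v(\lambda))$ lies in the interior of the part of $V$ where $\vartheta$ is constant, and
$$\partial_\lambda\,u(g_\lambda^j(v(\lambda)))=(-d)^ja_v(1+o(1))\quad\text{as }r\to0,$$
where $a_v\neq0$ is a constant.
\end{lemma}
\begin{proof}
By the choice of $\widetilde G$ we have $u(v(\lambda))=a_v\lambda(1+O(\lambda))$ with $a_v\neq0,$ and $g_\lambda(u)=-d\cdot u\,(1+O(\lambda)).$ Hence $u(g_\lambda^j(v(\lambda)))=(-d)^ja_v\lambda(1+O((j+1)r))$ for $|\lambda|\leq4r,$ as long as $d^jr$ is less than a small constant. We conclude by Cauchy's estimate.
\end{proof}

Let $a\in U_2.$ After a unitary change of $X$ we have $\pi(a)=[1:0:\cdots:0],$ and we get affine coordinates $(z,y)\in\Cb\times\Cb^{k-1}$ with $\pi(z,y)=(z,0).$ We rescale $z$ so that $\partial/\partial z$ has norm one at $\pi(a).$ This is the \textit{chart at $a$}, and $\eb=\partial/\partial z$ is the \textit{horizontal vector} at $a.$ We use on $U_2$ the Hermitian metric for which $\eb$ is a unit vector orthogonal to the fiber of $\pi,$ the fibers having their Fubini-Study metric. Thus $\pi$ is $1$-Lipschitz. We fix $s_0$ so small that balls of radius $3s_0$ are almost round in these charts.

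Until the end of Section \ref{sec julia}, $H$ is fixed with $\|H\|\leq b$ and we write $f_\lambda=f_{\lambda,H}.$ For $x\in U_2$ and $\lambda$ in a fixed neighborhood of $0,$
\begin{equation}\label{eq dissip}
f_\lambda(x)=g_\lambda(\pi(x))+O(b)\ \text{ in the $\mathcal C^3$ norm},\qquad\|\wedge^2Df_\lambda^j\|\leq(Cb)^j.
\end{equation}
Fix $\Lambda\geq10,$ independent of $b,$ such that the first and second derivatives of $(\lambda,x)\mapsto f_\lambda^j(x)$ are bounded by $\Lambda^j$ for $j\geq1.$ For $v\in U$ we set
$$\Gamma_{v,j}(\zeta)=f_\lambda^j(v+\zeta\eb),\qquad D_j(v)=|\Gamma_{v,j}'(0)|.$$

Let $\kappa=\lceil300\log\Lambda\rceil$ and $B=\Lambda^{100\kappa}.$ The remaining constants are chosen in the order
$$K,\quad\alpha,\quad m_0,\quad M,\quad\delta,\quad r,\quad b.$$
Each is large ($K,m_0,M$) or small ($\alpha,\delta,r,b$) in terms of the previous ones, and $m_0,M$ are integers. In Sections \ref{sec crit} to \ref{sec excl}, the constants implicit in $O,$ $\lesssim$ and $\asymp$ do not depend on $\alpha$ or on later constants, and $o(1)$ is a quantity that these choices make uniformly as small as we wish. A function is \textit{nearly constant} if the ratio of any two of its values is $1+o(1).$

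\section{Critical orbits}\label{sec crit}

Let $|\lambda|\leq r$ and $m\geq1.$ An orbit $a=(a_j)_{j\geq-m}$ of $f_\lambda$ in $U$ is \textit{$m$-regular} if
\begin{equation}\label{eq regular}
\|Df_\lambda^j(a_{-j})\|\geq B^{-2j}\quad\text{and}\quad D_j(a_1)\geq B^{-2j}\quad\text{for }1\leq j\leq m.
\end{equation}
It is \textit{$m$-critical} if in addition
$$\|Df_\lambda^{2j+1}(a_{-j})\|\leq b^{j/3}\quad\text{for }1\leq j\leq m.$$
Both properties pass from $m$ to smaller integers.

\begin{lemma}\label{le normal}
There is $K\geq B$ such that the following holds for $b$ small. Let $a$ be an $m$-regular orbit of $f_{\lambda_0}$ and let $(z,y)$ be the chart at $a_0.$ For $1\leq j\leq m$ there are holomorphic maps $h_j$ and $\psi_j,$ with values in $\Cb^{k-1}$ and $\Cb,$ defined for $|\lambda-\lambda_0|,|z|<K^{-j},$ with these properties.
\begin{enumerate}
\item[(i)] We have $\psi_j(\lambda_0,0)=0.$ The $\mathcal C^2$ norms of $h_j$ and $\psi_j-g_\lambda$ are at most $b^{1/2},$ where $g_\lambda$ is read in the charts at $a_0$ and $a_1.$ The $\mathcal C^2$ norm of $\psi_m-\psi_j$ is at most $b^{j/2}.$
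\item[(ii)] For $(\lambda,x)$ in the ball of radius $K^{-2j}$ centered at $(\lambda_0,a_{-j}),$ and $z=z(f_\lambda^j(x)),$ the equalities
$$f_\lambda^j(x)=(z,h_j(\lambda,z)),\qquad f_\lambda^{2j+1}(x)=f_\lambda^j(a_1+\psi_j(\lambda,z)\eb)$$
hold up to errors of $\mathcal C^1$ norm at most $b^{j/2}.$
\item[(iii)] On this ball, each of the numbers $\|Df_\lambda^{2j+1}(x)\|$ and $|\partial_z\psi_j(\lambda,z)|$ is at most $b^{j/2}$ plus $K^j$ times the other.
\item[(iv)] If $|z|\leq K^{-3j},$ then $z=z(f_{\lambda_0}^j(x))$ for some $x$ with $\dist(x,a_{-j})\leq K^j|z|.$
\end{enumerate}
\end{lemma}
\begin{proof}
We start with a general remark. Let $\Phi(\lambda,x)$ be holomorphic on a ball of radius $1/R$ centered at $(\lambda_0,x_*),$ with first and second derivatives bounded by $R\geq2$ and $\|\wedge^2D_x\Phi\|\leq\epsilon.$ Suppose that $|\ell(D_x\Phi\,w)|\geq1/R$ at the center, for a unit vector $w$ and a unit linear form $\ell.$ By the implicit function theorem, the equation $\ell\Phi(\lambda,x)=\ell\Phi(\lambda,x_*+\Psi w)$ defines a holomorphic function $\Psi(\lambda,x)$ on a ball of radius $R^{-O(1)},$ and $x$ is joined to $x_*+\Psi w$ by a path of length at most $1$ in a level set of $\ell\Phi(\lambda,\cdot).$ If $w'$ is a unit vector tangent to this set, contracting $D_x\Phi\,w\wedge D_x\Phi\,w'$ with $\ell$ gives $|D_x\Phi\,w'|\lesssim R\epsilon.$ Hence
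\begin{equation}\label{eq factor}
\Phi(\lambda,x)=\Phi(\lambda,x_*+\Psi(\lambda,x)w)+O(R\epsilon).
\end{equation}
Below, $C$ denotes constants which depend on $B$ but not on $j$ or $b.$ The identities at level $j$ hold on balls of radius $C^{-j}.$ By Cauchy's estimates, an error $O((Cb)^j)$ keeps this form in the $\mathcal C^3$ norm.

Consider first $\Phi=f_\lambda^j$ near $a_{-j},$ with $\ell=z.$ Assume for the moment that
\begin{equation}\label{eq horiz}
\|dz\circ Df_{\lambda_0}^j(a_{-j})\|\gtrsim B^{-2j}.
\end{equation}
The remark applies with $R=C^j$ and a suitable $w_j.$ The curve $\zeta\mapsto f_\lambda^j(a_{-j}+\zeta w_j)$ is the graph of a map $h_j(\lambda,\cdot),$ and \eqref{eq factor} reads
\begin{equation}\label{eq past}
y\circ f_\lambda^j=h_j(\lambda,z\circ f_\lambda^j)+O((Cb)^j).
\end{equation}
We prove \eqref{eq horiz} by induction, together with $\|h_j\|_{\mathcal C^3}=O(b).$ Both hold for $j=1$ by \eqref{eq dissip}. If they hold up to $j,$ differentiating \eqref{eq past} and composing with $Df_{\lambda_0}(a_{-j-1})$ gives
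$$\|dy\circ Df_{\lambda_0}^{j+1}\|\leq\|dz\circ Df_{\lambda_0}^{j+1}\|+O((Cb)^j)$$
at $a_{-j-1}.$ With \eqref{eq regular}, this yields \eqref{eq horiz} for $j+1,$ with a constant independent of $j.$ Evaluating \eqref{eq past} at the points $f_\lambda(a_{-j-1}+\zeta w_{j+1})$ gives $h_{j+1}-h_j=O((Cb)^j).$ Summing these differences completes the induction.

Consider next $\Phi=f_\lambda^j$ near $a_1,$ with $w=\eb.$ We get functions $\Psi_j$ vanishing at $(\lambda_0,a_1)$ such that
\begin{equation}\label{eq future}
f_\lambda^j(x)=f_\lambda^j(a_1+\Psi_j(\lambda,x)\eb)+O((Cb)^j).
\end{equation}
Apply $f_\lambda$ to this identity and compare with the next one. The curve $\zeta\mapsto f_\lambda^{j+1}(a_1+\zeta\eb)$ has a $C^{j+1}$-Lipschitz inverse, so $\Psi_{j+1}-\Psi_j=O((Cb)^j).$ In the same way, \eqref{eq dissip} shows that $\Psi_1$ is within $O(b)$ of the first coordinate of the chart at $a_1.$

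Set $\psi_j(\lambda,z)=\Psi_j(\lambda,f_\lambda(z,h_j(\lambda,z))).$ Take $K$ large and then $b$ small. Property (i) follows by summing the differences, and (ii) from \eqref{eq past} and \eqref{eq future}. Up to $O((Cb)^j),$ the differential $Df_\lambda^{2j+1}$ is the product of $\Gamma_{a_1,j}'(\psi_j),$ of $\partial_z\psi_j$ and of $d(z\circ f_\lambda^j).$ The first and last factors have norms between $C^{-j}$ and $C^j,$ whence (iii). For (iv), take $x$ on the line $a_{-j}+\Cb w_j.$
\end{proof}

We record two consequences. If $c$ is an $m$-critical orbit of $f_\lambda$ and $(\lambda,c_{-m})$ lies in the ball of (ii) with $j=m,$ then
\begin{equation}\label{eq near}
|\partial_z\psi_m(\lambda,z(c_0))|\leq b^{m/4}.
\end{equation}
In particular, taking $a=c,$ the point $\pi(c_0)$ is within $O(b^{1/4})$ of a critical point of $g_\lambda.$ Next, if $m\geq m_0$ and $\pi(a_0)$ is close to $\Crit,$ then $\partial_z^2\psi_m$ is nearly constant and of modulus $\asymp1,$ because the critical points are simple.

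Set $\rho_m=K^{-1000m}.$ Let $(x_j)_{j\geq0}$ be an orbit of $f_\lambda$ in $U_{1/2}$ and let $m\leq t.$ We say that $x_t$ is \textit{$m$-deep} if $f_\lambda$ has an $m$-critical orbit $c$ with
$$\dist(x_{t-m},c_{-m})\leq\rho_m.$$
This property also passes to smaller integers. The \textit{depth} of $x_t$ is the largest such $m,$ or $0$ if there is none.

\begin{lemma}\label{le create}
Suppose that $a_j=x_{t+j}$ satisfies \eqref{eq regular} with $2B^{-2j}$ in place of $B^{-2j}.$ If $\partial_z\psi_m(\lambda,\cdot)$ has a zero $z_*$ with $|z_*|\leq K^{-m}\rho_m,$ then $x_t$ is $m$-deep.
\end{lemma}
\begin{proof}
By (iv) there is an orbit $c$ with $z(c_0)=z_*$ and $\dist(c_{-m},a_{-m})\leq\rho_m.$ The quantities in \eqref{eq regular} for $a$ and $c$ differ by $O(\Lambda^{2m+1}\rho_m),$ so $c$ is $m$-regular. By (i), $|\partial_z\psi_j(\lambda,z_*)|\leq b^{j/2}$ for $j\leq m.$ Hence $c$ is $m$-critical by (iii).
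\end{proof}

\section{Admissible discs}\label{sec discs}

An \textit{admissible disc at time $t$} is a disc $\Delta=\Db(\zeta_0,s)\subset L$ with $s\leq s_0,$ together with holomorphic maps $\lambda:\Delta\to\Db(0,3r)$ and $x_0:\Delta\to U_{1/2},$ such that $|\lambda(\zeta_0)|\leq r$ and the maps $x_j(\zeta)=f_{\lambda(\zeta)}^j(x_0(\zeta))$ satisfy
$$\pi(x_t(\zeta))=\zeta,\qquad|x_{t-j}'|\leq2B^j\quad\text{for }0\leq j\leq t.$$
Its \textit{slope} is $\eta=\sup|\lambda'|.$ Its \textit{central orbit} is $x_j=x_j(\zeta_0),$ and its \textit{depth} is the depth of $x_t.$ Since $|x_t'|\geq1,$ the chain rule gives
\begin{equation}\label{eq goodpast}
\|Df_{\lambda(\zeta_0)}^j(x_{t-j})\|\geq B^{-j}/4\geq2B^{-2j}\quad\text{if }1\leq j\leq t\text{ and }\Lambda^j\eta\leq1/2.
\end{equation}

A \textit{step of length $\ell$} produces an admissible disc $\Delta'$ at time $t+\ell,$ by composing $\lambda$ and $x_0$ with a univalent map $\chi:\Delta'\to\Delta$ which sends center to center. We require $|\chi'|\leq1,$ and $|x_j'|\leq2$ on $\Delta'$ for $t\leq j\leq t+\ell.$ We use two kinds of steps.

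\begin{lemma}[Free step]\label{le free}
There are $N$ and $\eta_0>0,$ depending on $\delta,$ such that if $\dist(\zeta_0,\Crit)\geq\delta$ and $\eta\leq\eta_0,$ there is a step of length $p=p(\zeta_0)\leq N$ with $|\chi'|\leq e^{-p/5}$ and new radius $\min(s_0,e^{p/5}s).$
\end{lemma}
\begin{proof}
Let $N$ bound $p$ outside the $\delta$-neighborhood of $\Crit.$ The branch $\chi_0$ of Lemma \ref{le branch} maps the disc of radius $\min(3s_0,e^{p/4}s)$ about $g^p(\zeta_0)$ into $\Delta.$ For $1\leq j\leq N,$ the map $x_{t+j}(\cdot)$ is as close as we wish to $g^j$ in the $\mathcal C^1$ norm when $\eta_0,r,b$ are small. So $\pi\circ x_{t+p}\circ\chi_0$ is $\mathcal C^1$-close to the identity. We take for $\chi$ its inverse followed by $\chi_0.$
\end{proof}

\begin{lemma}\label{le enter}
If $\eta=0,$ $t\geq m_0$ and $\dist(\zeta_0,\Crit)<\delta,$ then the depth is at least $m_0.$
\end{lemma}
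\begin{proof}
The point $x_{t+1}$ is close to $P,$ so $D_j(x_{t+1})\geq1$ for $j\leq m_0.$ By \eqref{eq goodpast}, the first assumption of Lemma \ref{le create} holds. Moreover $\partial_z\psi_{m_0}$ has a zero of modulus $O(\delta+r+b^{1/2}),$ which is less than $K^{-m_0}\rho_{m_0}.$
\end{proof}

We say that a point $v$ is \textit{$n$-expanding} for $f_\lambda$ if, for $1\leq p\leq n,$ we have $D_p(v)\geq e^{p/6}$ and
$$\dist(\Gamma_{v,j}(\zeta),\Gamma_{v,j}(0))\leq2s_0\quad\text{whenever }j\leq p\text{ and }|\zeta|\leq\tfrac{s_0}{10}D_p(v)^{-1.01}.$$

\begin{lemma}[Bound step]\label{le bound}
Consider an admissible disc of depth $m$ with $m_0\leq m<t,$ and set $\rho=\rho_m.$ Suppose that $\eta\leq\rho^\kappa$ and that $x_t$ is $m$-deep by means of a critical orbit $c$ for which $c_1$ is $\lfloor12\log(1/\rho)\rfloor$-expanding. Then there is a step with $|\chi'|\leq\rho^{3/4}$ and new radius $\rho^{-3/4}\min(s,\rho).$ Its length depends only on $c$ and $m,$ and is at most $12\log(1/\rho).$
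\end{lemma}
\begin{proof}
Let $\lambda_0=\lambda(\zeta_0)$ and $\sigma=\dist(\zeta_0,\pi(c_0)).$ We first show that
$$\rho^{1.02}\leq\sigma\leq\rho^{0.99}.$$
The upper bound holds since $\sigma\leq\Lambda^m\rho.$ Also $x_{t+1}$ is within $\Lambda^{m+1}\rho$ of $c_1,$ so $D_j(x_{t+1})\geq1/2$ for $j\leq m+1.$ With \eqref{eq goodpast}, the central orbit satisfies the first assumption of Lemma \ref{le create} at level $m+1.$ By \eqref{eq near} and (i), its function $\partial_z\psi_{m+1}$ is $O(b^{m/4})$ at $z(c_0),$ so it has a zero of modulus $O(\sigma+b^{m/4}).$ If $\sigma<\rho^{1.02},$ then $x_t$ would be $(m+1)$-deep, which is excluded.

From now on we apply Lemma \ref{le normal} to $c.$ Let $\psi(\zeta)=\psi_m(\lambda_0,z(\zeta)),$ $\Gamma_j=\Gamma_{c_1,j}$ and $D_j=D_j(c_1).$ Restrict $\Delta$ to the concentric disc of radius $\min(s,\rho^{1.03}).$ At $\pi(c_0)$ we have $\psi=0$ and $|\psi'|\leq b^{m/4}.$ So on the restricted disc, $|\psi|\lesssim\rho^{1.98}$ and $\psi'$ is nearly constant, of modulus $\asymp\sigma.$

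Let $p$ be the first integer with $D_p\geq\rho^{-1.85}.$ Then
$$m<p\leq12\log(1/\rho)-1,\qquad D_p\leq\Lambda\rho^{-1.85},\qquad D_j\leq D_p\ \text{ for }j\leq p.$$
As $c_1$ is expanding, the maps $\Gamma_j$ with $j\leq p$ are bounded in charts on the disc of radius $\rho^{1.87}.$ Cauchy's estimate gives
$$\Gamma_j'(\psi(\zeta))=\Gamma_j'(0)+O(\rho^{1.98-3.74})=\Gamma_j'(0)+o(D_p).$$
The point $(\lambda(\zeta),x_{t-m}(\zeta))$ stays in the ball of (ii). We use (ii), replace $\lambda(\zeta)$ by $\lambda_0$ and iterate $j-m$ more times. For $m\leq j\leq p,$ this shows that $x_{t+1+j}(\cdot)$ and $\Gamma_j\circ\psi$ differ in the $\mathcal C^1$ norm by
$$O\big(K^{2m}\Lambda^p(\eta+b^{m/2})\big)\leq\rho.$$
By \eqref{eq dissip}, the vertical component of $\Gamma_p'(0)$ is $O(bD_{p-1}).$ Therefore the derivative of $\pi\circ x_{t+1+p}$ is nearly constant, of modulus
$$(1+o(1))D_p|\psi'|\gtrsim\rho^{-0.83}.$$
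This map is thus univalent. Its image contains the disc about $\pi(x_{t+1+p})$ of radius $\rho^{-0.8}\min(s,\rho^{1.03})\geq\rho^{-3/4}\min(s,\rho).$ The last number is at most $\rho^{1/4}<s_0.$ Let $\chi$ be the inverse map. Before composition with $\chi,$ we have $|x'_{t+1+j}|\leq(1+o(1))D_p|\psi'|$ for $m\leq j\leq p,$ and $|x_j'|\lesssim\Lambda^m$ for $t\leq j\leq t+m.$ So $\chi$ defines a step of length $p+1.$
\end{proof}

The next lemma says that an admissible disc locally sees only one critical point.

\begin{lemma}\label{le separate}
Let $m_0\leq m\leq t,$ $\rho=\rho_m$ and $\eta\leq\rho.$ Let $\zeta_1,\zeta_2\in\Delta$ be at distance at most $\rho^{1/2}.$ Suppose that for $i=1,2$ the map $f_{\lambda(\zeta_i)}$ has an $m$-critical orbit $c^i$ with $\dist(c^i_{-m},x_{t-m}(\zeta_i))\leq2\rho.$ Then $\dist(\zeta_1,\zeta_2)\leq\rho^{0.9}.$
\end{lemma}
\begin{proof}
Apply Lemma \ref{le normal} to $c^1.$ The points $(\lambda(\zeta_i),c^i_{-m})$ are at distance $O(B^m\rho^{1/2}),$ so \eqref{eq near} holds for both orbits. Since $\partial_z^2\psi_m$ is nearly constant of modulus $\asymp1$ and $\partial_\lambda\partial_z\psi_m$ is bounded, we get $|z(c^1_0)-z(c^2_0)|\lesssim b^{m/4}+\eta.$ Finally, $\dist(\zeta_i,\pi(c^i_0))\leq2\Lambda^m\rho.$
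\end{proof}

\section{Exclusion of parameters}\label{sec excl}

Let $c$ be an $m_0$-critical orbit of $f_\lambda.$ The part of the line $c_1+\Cb\eb$ above $\Db(\pi(c_1),s_0)$ is an admissible disc at time $0,$ of slope $0.$ We say that $c$ is \textit{$n$-good} if this disc can be brought to a time $>n$ by free and bound steps, in such a way that for each $t\leq n,$ the depths of the bound steps starting at times $\leq t$ have sum at most $\alpha t.$

By Lemma \ref{le start}, and since $b$ is chosen after $r,$ the orbit of $c_1$ projects into $V$ up to time $n_r.$ All steps starting at times $\leq n_r$ are therefore free and of length $1,$ and $c$ is always $n_r$-good.

\begin{lemma}\label{le good}
If $c$ is $n$-good, then $c_1$ is $n$-expanding.
\end{lemma}
\begin{proof}
Let $1\leq p\leq n$ and let $t$ be the first time $\geq p$ reached by the steps. The bound steps used so far have total length $O(\alpha p).$ A free step of length $>1$ occurs only if $p>n_r,$ and then $N\leq\alpha p.$ So $t-p=O(\alpha p).$

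Let $\chi$ be the composition of the maps given by these steps. At the center, $|\chi'|D_t(c_1)=|x_t'|\geq1.$ Hence
$$D_p(c_1)\geq\Lambda^{p-t}D_t(c_1)\geq e^{p/5-O(\alpha p)}\geq e^{p/6}.$$
A free step does not decrease the radius, and a bound step turns the radius $s$ into at least $\min(s,\rho^{1/4}).$ So the radius at time $t$ is at least $s_0e^{-O(\alpha p)}.$ By Koebe's theorem, the image of $\chi$ contains a disc of radius $\frac{s_0}{5}e^{-O(\alpha p)}/D_p(c_1),$ and $e^{-O(\alpha p)}\geq D_p(c_1)^{-0.01}.$ Since $|x_j'|\leq2$ on the last disc for all $j\leq t,$ the lemma follows.
\end{proof}

Let $E_n$ be the set of $\lambda\in\Db(0,r)$ such that, for all $m\geq m_0,$ every $m$-critical orbit of $f_\lambda$ is $\min(n,Mm)$-good. These sets decrease and $E_{n_r}=\Db(0,r).$

\begin{proposition}\label{prop area}
For $n>n_r,$ the set $E_{n-1}\setminus E_n$ has outer area at most $r^2K^{-\alpha n}.$
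\end{proposition}
\begin{proof}
Let $\mu=\lceil n/M\rceil.$ By the choice of $M$ and $r,$ we have $\mu\geq m_0$ and $\mu=o(\alpha n).$

\medskip\noindent\textit{Returns.} For each $\lambda\in E_{n-1}\setminus E_n,$ choose a $\mu$-critical orbit $c$ which is $(n-1)$-good but not $n$-good. Choose also steps showing that it is $(n-1)$-good, and stop them at the first time $\geq n.$ This time is exactly $n,$ and the center of the last disc is $\delta$-close to $\Crit,$ since otherwise $c$ would be $n$-good. By Lemma \ref{le enter}, this disc has depth $m_*\geq m_0.$

If $m_*\leq\alpha n,$ then $12\log(1/\rho_{m_*})\leq\min(n-1,Mm_*).$ As $\lambda\in E_{n-1},$ Lemmas \ref{le good} and \ref{le bound} then provide a bound step at time $n.$ Hence in all cases the sum of $m_*$ and of the earlier depths exceeds $\alpha n.$

We call \textit{returns} the pairs $(t,m)$ formed by the starting time and the depth of a bound step, together with the pair $(n,\min(m_*,\lfloor\alpha n\rfloor+1)).$ At each return, $x_t$ is $m$-deep and $m_0\leq m\leq2\alpha t.$ The sum of the integers $m$ exceeds $\alpha n.$

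\medskip\noindent\textit{Parameter discs.} Divide the pairs $(\lambda,c_{-\mu})$ into $O(K^{6(k+1)\mu})\leq K^{\alpha n}$ classes of diameter at most $K^{-3\mu}.$ Fix a class, and apply Lemma \ref{le normal} to one of its members, with parameter $\lambda_*.$ The equation $\partial_z\psi_\mu=0$ has a unique solution $z(\lambda)$ for $|\lambda-\lambda_*|<2K^{-2\mu}.$ Set
$$v(\lambda)=f_\lambda\big(z(\lambda),h_\mu(\lambda,z(\lambda))\big).$$
By (i), the $\mathcal C^1$ distance from $v$ to a critical value of $g_\lambda$ tends to $0$ with $b,$ uniformly in $\mu.$ By \eqref{eq near} and (ii), each member of the class satisfies
\begin{equation}\label{eq class}
\dist(c_1,v(\lambda))=O(b^{\mu/4}).
\end{equation}

For a member $\lambda,$ translate $v$ in a chart so that its value at $\lambda$ is $c_1,$ and restrict it to $\Db(\lambda,\min(r,K^{-2\mu})).$ By Lemma \ref{le start}, the projection to $L$ of the $n_r$-th iterate of this curve has nearly constant derivative, of modulus $\asymp1/r,$ and the earlier iterates have smaller derivatives. Inverting this projection gives an admissible disc at time $n_r,$ of radius $K^{-3\mu}$ and slope $O(r).$ Its parameter map is univalent and its central orbit is the orbit of $c_1.$

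We can apply to this disc steps of the same kinds and lengths as those chosen for $c,$ up to time $n.$ Only the conditions on the slope have to be checked. The initial slope is at most $\min(\eta_0,e^{-n_r/50}),$ and a step of length $\ell$ divides the slope by at least $e^{\ell/50}.$ So at a return $(t,m)$ the slope is at most $e^{-t/50}\leq\rho_m^\kappa,$ because $m\leq2\alpha t.$

\medskip\noindent\textit{Essential returns.} A return $(t,m)$ is \textit{essential} if the radius $s$ of the parameter disc at time $t$ is at least $\rho_m^{1/2}.$ The quantity $\rho_m^{-3/4}\min(s,\rho_m)$ is always at most $1.$ It is at least $\rho_m^{1/4}s$ if the return is essential, and at least $\rho_m^{-1/4}s$ if it is not. Free steps do not decrease the radius. If $\Sigma$ and $\Sigma'$ are the sums of the integers $m$ over the essential returns and over the others, we get $K^{-3\mu}K^{250(\Sigma'-\Sigma)}\leq1.$ So $\Sigma'\leq\Sigma+\mu,$ and therefore $\Sigma\geq\alpha n/3.$

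\medskip\noindent\textit{The area estimate.} Let $Z$ be the set of parameters of our class with a given list $(t_1,m_1),\dots,(t_q,m_q)$ of essential returns, where $t_1<\dots<t_q.$ For $\lambda\in Z,$ let $\lambda_i(\cdot)$ be the parameter map of its disc at time $t_i,$ let $\zeta_i$ be the center of this disc, and set
$$R_i(\lambda)=\rho_{m_i}^{1/2}|\lambda_i'(\zeta_i)|/100.$$
The bound step at time $t_i$ gives $R_{i+1}\leq\rho_{m_i}^{1/4}R_i$ for $i<q.$ We put $R_{q+1}=\rho_{m_q}^{1/4}R_q.$ We claim that for $\lambda,\tilde\lambda\in Z,$
\begin{equation}\label{eq gap}
|\tilde\lambda-\lambda|\leq3R_i(\lambda)\quad\Longrightarrow\quad|\tilde\lambda-\lambda|\leq\rho_{m_i}^{1/4}R_i(\lambda).
\end{equation}
Write $\rho=\rho_{m_i}.$ By Koebe's theorem, $\tilde\lambda=\lambda_i(\zeta)$ with $\dist(\zeta,\zeta_i)\leq\rho^{1/2}/2.$ Let $\tilde c$ be the critical orbit chosen for $\tilde\lambda.$ By \eqref{eq class}, the orbits of $x_0(\zeta)$ and $\tilde c_1$ under $f_{\tilde\lambda}$ stay within $O(\Lambda^nb^{\mu/4})\leq\rho$ of each other up to time $n.$ Here we use that $n\leq M\mu$ and that $b$ is chosen after $M.$ The orbits of $c_1$ and $\tilde c_1$ are both $m_i$-deep at time $t_i,$ so Lemma \ref{le separate} gives $\dist(\zeta,\zeta_i)\leq\rho^{0.9}.$ By Koebe's theorem again, $|\tilde\lambda-\lambda|\lesssim\rho^{0.4}R_i(\lambda).$ This proves \eqref{eq gap}.

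Let $Z_i=\cup_{\lambda\in Z}\Db(\lambda,R_i(\lambda)).$ By Vitali's lemma we can select disjoint discs from this family so that each disc of the family meets a selected one of at least half its radius. By \eqref{eq gap}, the selected discs, with their radii multiplied by $3\rho_{m_i}^{1/4},$ cover $Z_{i+1}.$ Hence
$${\rm area}(Z_{i+1})\leq9\rho_{m_i}^{1/2}\,{\rm area}(Z_i)\leq K^{-400m_i}\,{\rm area}(Z_i).$$
The slopes are $O(r),$ so $Z_1\subset\Db(0,2r).$ Thus $Z$ has outer area at most $4\pi r^2K^{-400\Sigma}.$ Since $m_0$ is large in terms of $\alpha,$ the sum of $K^{-400\Sigma}$ over all lists is at most
$$K^{-200\alpha n/3}\Big(1+\sum_{m\geq m_0}K^{-200m}\Big)^n\leq K^{-60\alpha n}.$$
Multiplying by the number of classes gives the proposition.
\end{proof}

Let $E=\cap_nE_n.$ As $n_r\to\infty$ when $r\to0,$ the set $\Db(0,r)\setminus E$ has outer area at most $\varepsilon r^2$ for $r$ small. If $\lambda\in E,$ Lemma \ref{le good} shows that the expansion assumption of Lemma \ref{le bound} always holds.

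\section{Julia set and support of the equilibrium measure}\label{sec julia}

In this section $\lambda\in E$ and $f=f_\lambda$ is an endomorphism of $\Pb^k.$ Implicit constants may now depend on $f,$ but not on $n.$

\begin{lemma}\label{le growth}
Let $\gamma:\Db(0,2)\to U_{1/2}$ be holomorphic, with first and second derivatives bounded by $C_\gamma.$ Let $n$ be large in terms of $C_\gamma,$ and let $n\leq j\leq16\kappa n.$ If $|\zeta_0|\leq1$ and $|(f^n\circ\gamma)'(\zeta_0)|\geq\Lambda^{-j},$ there is $t\in[n,\kappa j]$ such that $f^t\circ\gamma$ maps a subdomain of $\Db(\zeta_0,\Lambda^{-3j})$ bijectively onto a graph over a disc of radius $s_0$ in $L.$
\end{lemma}
\begin{proof}
Let $w_i=|(f^i\circ\gamma)'(\zeta_0)|$ and let $t_0\in[0,n]$ maximize $B^iw_i.$ Then $w_{t_0}\geq\Lambda^{-j}$ and $w_{t_0-i}\leq B^iw_{t_0}.$ Moreover $B^{n-t_0}\leq w_{t_0}/w_n\lesssim\Lambda^{17\kappa n},$ so $t_0\geq n/2.$ For $i\leq t_0,$ the derivative of $f^i\circ\gamma$ varies by $O(\Lambda^{-2j})$ on $\Db(\zeta_0,\Lambda^{-3j}).$ For $i=t_0,$ its vertical component at $\zeta_0$ is at most $CbBw_{t_0},$ with $C$ independent of $b.$ Inverting $\pi\circ f^{t_0}\circ\gamma,$ we get an admissible disc at time $t_0,$ of slope $0$ and radius $\Lambda^{-5j}\geq K^{-n}.$

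Consider any admissible disc for $f$ of slope $0$ and radius $s\geq K^{-n},$ at a time $\geq t_0.$ Let $m'\geq m_0$ be the least integer with $\rho_{m'}^{2/3}\leq s/10,$ so that $m'<t_0.$ Take the center and a point at distance $\rho_{m'}^{2/3}$ from it. By Lemma \ref{le separate}, one of them is not $m'$-deep. We pass to the disc of radius $0.9s$ about that point.

If the point is at distance at least $\delta$ from $\Crit,$ we make a free step. Otherwise its depth $m$ satisfies $m_0\leq m<m',$ and we make a bound step. In this case $\rho_m^{2/3}>s/10,$ so the new radius is at least $\rho_m^{-5/12}s/10\geq\rho_m^{-1/4}s.$ In both cases, if $\ell$ is the length of the step, the new radius is at least $\min(s_0,e^{\ell/50}s).$

We repeat this operation. The radius $s_0$ can only be reached by a free step, so it is reached within $250j\log\Lambda+N$ iterations. From then on $m'=m_0,$ all steps are free and the radius remains $s_0.$ This gives a suitable $t$ with $n\leq t\leq n+250j\log\Lambda+N\leq\kappa j.$
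\end{proof}

The lemma says nothing about a disc whose images collapse very fast. The three circles theorem excludes this on a line.

\begin{proposition}\label{prop julia}
The Julia set of $f$ contains $U.$
\end{proposition}
\begin{proof}
Otherwise there is a point $x\in U_{1/2}$ in the Fatou set. It lies on a projective line contained in $U_{1/2}.$ The iterates are not normal on this line, since the areas of its images, counted with multiplicity, tend to infinity. Parametrize the line by $\gamma$ so that $\gamma(0)=x$ and $(f^n\circ\gamma)$ is not normal on $\Db(0,1).$

Let $S_n(R)=\max_{|\zeta|\leq R}|f^n(\gamma(\zeta))|,$ computed in a standard affine chart centered at $f^n(x).$ Where it is finite, $\log S_n$ is a strictly increasing convex function of $\log R.$ Fix $0<s_*<1$ such that the ball of radius $s_*$ in such a chart contains no graph over a disc of radius $s_0.$ By non-normality, there is an arbitrarily large $n_0$ with $S_{n_0}(1)>s_*.$ For $n\geq n_0,$ let $R_n<1$ be the largest $R$ such that $S_t(R)\leq s_*$ for all $t\in[n_0,n].$ Since $x$ is in the Fatou set, $\inf R_n>0.$

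Let $n\geq n_0$ and $n\leq j\leq16\kappa n.$ By Lemma \ref{le growth}, $|(f^n\circ\gamma)'|<\Lambda^{-j}$ on the disc of radius $R_{\kappa j}-\Lambda^{-3j}.$ Elsewhere in $\Db(0,1)$ this derivative is $O(\Lambda^n).$ Hence
\begin{equation}\label{eq small}
S_n(R_{\kappa j})\leq\Lambda^{-j/2}.
\end{equation}
Set $Q=4\kappa,$ $n_i=Q^in_0$ and $\varrho_i=-\log R_{n_i}.$ Since $S_{n_0}(R_{n_0})=s_*,$ the case $j=4n_0$ of \eqref{eq small} gives $\varrho_1>\varrho_0.$

Suppose that $\varrho_{i+1}>\varrho_i.$ Let $n=n_i$ and consider the concave increasing function $\Theta(\varrho)=-\log_\Lambda S_n(e^{-\varrho})$ for $\varrho\geq\varrho_i.$ There is $t\in(n,Qn]$ with $S_t(R_{n_{i+1}})=s_*,$ so $S_n(R_{n_{i+1}})\gtrsim\Lambda^{n-t}.$ Using also \eqref{eq small} with $j=16\kappa n,$ we obtain
$$\Theta(\varrho_i)\geq0,\qquad\Theta(\varrho_{i+1})\leq Qn,\qquad\Theta(\varrho_{i+2})\geq2Qn.$$
By concavity, $\varrho_{i+2}-\varrho_{i+1}\geq\varrho_{i+1}-\varrho_i.$ By induction $\varrho_i\to\infty,$ which contradicts $\inf R_n>0.$
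\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th local}]
It remains to show that $A\subset\supp(\nu).$ First, the mass of $T$ on a graph in $U$ over a disc of radius $s_0$ is bounded from below. Indeed, the lift $F$ of $f_{\lambda,H}$ preserves the cone over $U$ and satisfies $|F(W)|\asymp|W|^d$ there, uniformly for small $(\lambda,H).$ So on this cone the potential $\lim d^{-n}\log|F^n|$ of $T$ depends continuously on $(\lambda,H,W).$ For $(\lambda,H)=(0,0),$ it is the potential of the pull-back by $\pi$ of the equilibrium measure of $g,$ which has full support. The lower bound follows for $r$ and $b$ small.

Suppose that a point $a\in A$ is not in $\supp(\nu).$ Choose a small $\epsilon>0$ and a smooth function $\beta\geq0$ with $\langle\nu,\beta\rangle=0,$ equal to $1$ on the ball of radius $2\epsilon$ about $a.$ For each $n$ there is a line $L_n\subset U_{1/2}$ with $a\in f^n(L_n).$ The curve $f^n(L_n)$ leaves the ball of radius $\epsilon$ about $a.$ So the derivative of $f^n|_{L_n}$ is $\gtrsim\epsilon$ at some point sent into this ball. Apply Lemma \ref{le growth} at this point, with $j=n.$ Since $f^*T=d\cdot T,$ we get for $n$ large
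\begin{equation}\label{eq lower}
\langle[L_n]\wedge T,\beta\circ f^n\rangle\gtrsim d^{-\kappa n}.
\end{equation}

Fix an integer $q$ with $d^{-q}\Lambda^2\leq d^{-2\kappa},$ and set $\varphi=(\beta\circ f^n)\,d^{-qn}(f^{qn})^*\omega.$ Let $S$ be $\tau$ or $[L_n].$ The current $T-d^{-qn}(f^{qn})^*\omega$ has a potential which is $O(d^{-qn}),$ so
\begin{equation}\label{eq approx}
\langle S,\varphi\rangle=\langle S\wedge T,\beta\circ f^n\rangle+O(d^{-2\kappa n}).
\end{equation}
On $U,$ the form $\ddc\varphi$ is the pull-back by $f^n$ of a $(2,2)$-form of norm $O(\Lambda^{2qn}).$ By \eqref{eq dissip}, its norm is $O((Cb)^{2n}\Lambda^{2qn}),$ which is $O(d^{-2\kappa n})$ for $b$ small.

Let $A_\theta[X:Y]=[X:\theta Y].$ For $|\theta|<2$ it maps $U_{1/2}$ into $U.$ The function $h_S(\theta)=\langle S,A_\theta^*\varphi\rangle$ is smooth and non-negative. Since $S$ is closed, its Laplacian is $O(\|\ddc\varphi\|_{\infty,U}).$ So $h_S$ is within $O(d^{-2\kappa n})$ of a harmonic function. Moreover, $h_S(0)=\langle[L],\varphi\rangle$ does not depend on $S.$ Two applications of Harnack's inequality give
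$$h_{[L_n]}(1)\lesssim h_\tau(0)+d^{-2\kappa n}\lesssim h_\tau(1)+d^{-2\kappa n}.$$
As $\nu$ is invariant, $\langle\nu,\beta\circ f^n\rangle=0.$ With \eqref{eq lower} and \eqref{eq approx}, we get $d^{-\kappa n}\lesssim d^{-2\kappa n},$ a contradiction.
\end{proof}

\section{Dynamics outside the basin}

We now choose $H$ so that the dynamics outside the basin of $A$ is hyperbolic. Write $Y=(Y_2,\dots,Y_k)$ and $\Pb^j=\{Y_{j+1}=\dots=Y_k=0\},$ so that $\Pb^1=L.$ Starting from $F_1=G_\lambda,$ define lifts of endomorphisms of $\Pb^j$ by
$$F_j(W,Y_j)=\big(F_{j-1}(W)-\xi_jY_j^d,\ \epsilon_jY_j^d\big),\qquad W\in\Cb^j,$$
where $\xi_j$ is a regular value of $F_{j-1}$ for $\lambda=0,$ and $\epsilon_j\neq0$ is small. In the chart $Y_j=1$ of $\Pb^j$ the map is $W\mapsto(F_{j-1}(W)-\xi_j)/\epsilon_j.$ Its bounded orbits form a compact set $\Sigma_j$ close to the finite set $F_{j-1}^{-1}(\xi_j),$ and the map is expanding there. The other orbits converge to the attracting hyperplane $\Pb^{j-1}.$ All this holds for every small $\lambda.$

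By induction, the chain recurrent set of the map induced by $F_k$ is contained in $L\cup\Sigma_2\cup\dots\cup\Sigma_k.$ At a point of $\Sigma_j,$ the differential expands the tangent space of $\Pb^j$ and vanishes in the directions $Y_{j+1},\dots,Y_k.$

\begin{proof}[Proof of Theorem \ref{th main}]
Take $r$ and $b$ as in Theorem \ref{th local} with $\varepsilon=1,$ and with $r$ so small that the description above holds for $|\lambda|\leq r.$ Conjugation by $Y\mapsto\theta Y$ turns $F_k$ into $(G_\lambda,0)+H_0,$ where $H_0=O(\theta)$ does not depend on $\lambda.$ Fix $\theta\neq0$ such that $\|H_0\|<b.$ We keep the notation $\Sigma_j$ for the conjugated map.

Let $|\lambda|\leq r.$ Take small neighborhoods $\Omega_1\subset U$ of $L$ and $\Omega_j\Subset\{Y_j\neq0\}$ of $\Sigma_j.$ The chain recurrent set is upper semi-continuous in the map and contains all $\omega$-limit sets. So if $f$ is close to $f_{\lambda,H_0},$ each orbit of $f$ eventually stays in a single $\Omega_j.$ For $j\geq2,$ the map $f$ has on $\Omega_j$ an invariant cone field whose vectors are uniformly expanded. The points whose orbit stays in $\Omega_j$ are therefore in the Julia set. They form a closed set, once $\Omega_j$ is replaced by its closure, and it has empty interior by Montel's theorem. Hence the basin of $A$ is dense and its complement is contained in the Julia set.

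By compactness, these conclusions hold for $f_{\lambda,H}$ whenever $|\lambda|\leq r$ and $H$ belongs to some open neighborhood $\mathcal O\subset\{\|H\|<b\}$ of $H_0.$

Consider the set of $(\lambda,H)\in\Db(0,r)\times\mathcal O$ such that the Julia set contains $U$ and $\supp(\nu)=A.$ It is a Borel set. Indeed, the Julia set is the support of $T,$ which is continuous in $f,$ the measure $\nu=\lim d^{-n}(f^n)_*[L]\wedge T$ is a pointwise limit of continuous functions of $f,$ and $A$ is upper semi-continuous. By Theorem \ref{th local} and Fubini's theorem, this set has positive measure. The map $(\lambda,H)\mapsto f_{\lambda,H}$ is a submersion, so the corresponding endomorphisms form a set of positive measure in $\mathcal H_d(\Pb^k).$

These maps have empty Fatou set, and they satisfy (3) by the results of Dinh and Taflin recalled in the introduction. As $\nu$ is mixing with support $A,$ the restriction $f|_A$ is topologically mixing and has a dense orbit. Finally, by a theorem of Fakhruddin \cite{Fa}, an endomorphism outside a countable union of proper algebraic subsets of $\mathcal H_d(\Pb^k)$ has no periodic subvariety of dimension between $1$ and $k-1.$ The set $A$ is infinite and invariant. After removing a set of maps of measure zero, it is therefore Zariski dense.
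\end{proof}

\end{document}
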